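\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rk}[thm]{Remark}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bN}{\mathbb N}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\numberwithin{equation}{section}

\title{Iterations of arbitrary symplectomorphisms and $p$-adic analytic orbits in the Fukaya category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a dynamical Mordell--Lang theorem for symplectomorphisms in any mapping class. Let $\phi$ be an automorphism of a Weinstein manifold and $L$ a closed exact Lagrangian. Either the rank of the mod $p$ Floer cohomology of $\phi^k(L)$ with the cocores tends to infinity, or the orbit of $L$ is interpolated by $p$-adic analytic families. In the second case its Floer ranks in characteristic zero are eventually periodic, and it visits any algebraic family of objects along finitely many arithmetic progressions and a finite set. For smooth and proper Fukaya categories over any field, we show that an orbit either has bounded Floer complexity or escapes to infinity, and that bounded orbits have periodic ranks outside a set of density zero. Applications concern periods of Lagrangians, torsion in Floer cohomology, and Betti numbers over local rings.
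\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and the main results}
Let $f$ be an automorphism of an affine variety in characteristic zero. Bell \cite{Be} showed that the times at which an orbit of $f$ visits a given subvariety form finitely many arithmetic progressions and a finite set. Seidel proposed a symplectic counterpart, with a Lagrangian $L$ in the role of the point; see \cite[\S1.1]{K1}. The times at which $\phi^k(L)$ is isomorphic to one fixed object form a coset of a stabilizer, if there are any. The substance of the problem therefore lies in conditions that define subvarieties, such as a jump in the rank of a Floer group or membership in a family.

Kartal \cite{K1} treated symplectomorphisms isotopic to the identity. Assuming the Fukaya category is smooth, he proved that the rank of $HF(\phi^k(L),L')$ is constant apart from finitely many $k$, provided that $M$ is (negatively) monotone or the flux is generic. In \cite{K2} he extended the monotone case to real times and to Weinstein manifolds. Both papers place $\phi$ in a connected family of autoequivalences, which ties them to the identity component.

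Here we put no condition on the mapping class of $\phi$. In particular, $\phi$ may have positive categorical entropy. Fix a prime $p$.

\begin{thm}\label{thm:main}
Let $M$ be a Weinstein manifold with cocores $G_1,\dots,G_m$, and let $\phi$ and $L$ be as in Assumption \ref{as:integral}(a). Put
\[
c(k)=\sum_i\dim HF(G_i,\phi^k(L);\bF_p),\qquad k\in\bN .
\]
Exactly one of the following holds.
\begin{enumerate}
\item $c(k)\to\infty$. More precisely, for each $D\geq1$ at most $e^{CD^2}$ values of $k$ have $c(k)\leq D$, where $C$ depends only on $M$ and $p$.
\item $c$ is periodic, and there is $P\geq 1$ such that, for every brane $L'$, the sequence $\dim HF(L',\phi^k(L);\bQ_p)$ is eventually $P$-periodic. Moreover, for every algebraic family $\cT$ of objects, the set of $k$ for which $\phi^k(L)$ belongs to $\cT$ is a union of finitely many arithmetic progressions and a finite set.
\end{enumerate}
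\end{thm}

An \emph{algebraic family} is a twisted complex $T_z$ of branes over $\overline\bQ_p$ whose differential depends regularly on a point $z$ of an affine variety. An object \emph{belongs} to the family if it is isomorphic over $\overline\bQ_p$ to some $T_z$. For branes without local systems, ranks over $\bQ_p$ are ranks over $\bQ$, and any one prime may be used. For instance, if the mod $2$ ranks $c(k)$ are bounded along a subsequence, then all the rational rank sequences are eventually periodic.

The second alternative comes from the next theorem, which needs neither smoothness nor generation.

\begin{thm}\label{thm:local}
Under Assumption \ref{as:integral}, suppose that $\phi^N(L)$ is isomorphic to $L$ over $\bF_p$ for some $N\geq1$. Put
\[
d=\dim HF^{odd}(L,L;\bF_p),\qquad P=pN\,|\bF_p^d\rtimes GL_d(\bF_p)| .
\]
Let $k\in\bN$ range over one residue class modulo $P$.
\begin{enumerate}
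\item For every brane $L'$, the number $\dim HF(L',\phi^k(L);\bQ_p)$ is constant with finitely many exceptions, at which it is larger.
\item For every algebraic family $\cT$, the brane $\phi^k(L)$ belongs to $\cT$ either for finitely many $k$ or for all but finitely many $k$.
\end{enumerate}
\end{thm}

\begin{assump}\label{as:integral}
A brane is a closed, oriented, spin Lagrangian with a local system of finite free $\bZ_p$-modules. One of the following holds.
\begin{enumerate}
\item[(a)] $(M,\lambda)$ is a Liouville manifold, branes are exact, and $\phi^*\lambda-\lambda=dh$ with $h$ locally constant outside a compact set.
\item[(b)] $M$ is closed and monotone, and $\phi$ is any symplectomorphism. Branes are monotone, have minimal Maslov number at least $3$, and their fundamental groups have torsion image in $\pi_1(M)$.
\end{enumerate}
\end{assump}

Theorem \ref{thm:main} also holds in case (b), with the same proof, whenever the Fukaya category over $\bF_p$ is split generated by branes $G_1,\dots,G_m$ spanning a smooth subcategory.

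\begin{exmp}
Let $S$ and $L$ be the core spheres of an $A_2$ Milnor fibre, and let $\phi$ be the Dehn twist along $S$. The rank of $HF(L,\phi^k(L);\bF_2)$ grows linearly \cite{KS}, so the first alternative holds. Outside the identity component, a periodicity theorem has to be a dichotomy.
\end{exmp}

\begin{exmp}
Let $M=T^*Q$ for a closed spin manifold $Q$, let $\phi$ lift a diffeomorphism $f$ preserving the spin structure, and let $L$ be the zero section with a local system $\rho$. Then $c(k)$ is the rank of $\rho$, so the second alternative holds. The Floer groups against other local systems are $H^*(Q;\rho'^\vee\otimes f^k_*\rho)$. Here $f$ may be pseudo-Anosov, and the orbit of $\rho$ may be infinite.
\end{exmp}

\begin{exmp}
Theorem \ref{thm:local} follows from a statement about $A_\infty$-categories, Theorem \ref{thm:abstract}. Applied to the structure sheaf of a $\bZ_p$-point of a smooth projective scheme, that statement gives the dynamical Mordell--Lang theorem of \cite{BGT1} for its automorphisms. Related results for coherent sheaves are in \cite{BSS}.
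\end{exmp}

The Fukaya category of a general closed manifold is defined over a Novikov field, where no pigeonhole argument is available. The dichotomy nevertheless survives.

\begin{thm}\label{thm:field}
Let $\bK$ be any field, suppose Assumption \ref{as:field} holds, and put $c(k)=\sum_i\dim_\bK HF(G_i,\phi^k(L))$. There is a function $F$, depending on $\phi$ and the $G_i$ but not on $L$, such that
\begin{equation}\label{eq:convex}
c(k)\leq F\big(\max\{c(a),c(b)\}\big)\qquad\text{whenever }a\leq k\leq b .
\end{equation}
Hence either $c(k)\to\infty$ as $k\to+\infty$, or $c$ is bounded on $\bN$. In the second case, $\dim_\bK HF(L',\phi^k(L))$ agrees with a periodic function of $k\in\bN$ outside a set of Banach density zero.
\end{thm}

\begin{assump}\label{as:field}
There is a smooth and proper Fukaya category over $\bK$, split generated by $G_1,\dots,G_m$, in which $\phi^j(G_i)$, $\phi^j(L)$ and $\phi^j(L')$ define objects for all $j\in\bZ$. If $X$ is one of these branes, then $HF(\phi^{-j}(X),\phi^k(L))\cong HF(X,\phi^{k+j}(L))$.
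\end{assump}

For closed manifolds this is the smoothness and generation hypothesis of \cite{K1}, with no monotonicity, no genericity and no condition on the mapping class. It always holds for closed exact Lagrangians in a Weinstein manifold (\S\ref{sec:input}).

We give two applications. The first extends the corollary of \cite{K1} on Seidel's conjecture to all mapping classes.

\begin{cor}\label{cor:torsion}
In the situation of Theorem \ref{thm:local}, exactly one of the following holds.
\begin{enumerate}
\item $\phi^P(L)\cong L$ over $\overline\bQ_p$. Then $\{k:\phi^k(L)\cong L'\}$ is empty or an arithmetic progression whose difference divides $P$.
\item The branes $\phi^k(L)$ are pairwise non-isomorphic over $\overline\bQ_p$, and there are integers $\kappa\geq1$ and $\nu$ such that
\[
\big|HF(L,\phi^{Pp^j}(L);\bZ_p)_{\mathrm{tors}}\big|=p^{\kappa j+\nu}\qquad\text{for all large }j .
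\]
\end{enumerate}
\end{cor}

The second comes from applying the proof of Theorem \ref{thm:field} to syzygies. Ramras \cite{Ra} asked whether a sequence of Betti numbers over a local ring must be eventually constant or tend to infinity; see also \cite[\S4.3]{Av}. The corollary settles the unbounded half of this question for a large class of rings. We do not know it from the literature.

\begin{cor}\label{cor:betti}
The Betti numbers of a finitely generated module over a Cohen--Macaulay local ring containing a field are either bounded or tend to infinity. The same holds over any finite-dimensional algebra.
\end{cor}

These results have two limits. When $c(k)\to\infty$, we make no claim about an individual rank sequence. Also, we do not prove that the exceptional set in Theorem \ref{thm:field} is finite in characteristic zero. Remark \ref{rk:flops} explains why that should be hard.

\subsection{Idea of the proof}
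An arbitrary $\phi$ need not lie in an analytic group of autoequivalences, so we interpolate the orbit of $L$ instead of $\phi$ itself. Over a finite field, a smooth category has only finitely many objects of bounded complexity. An orbit that does not escape is therefore periodic modulo $p$, say with period $N$.

The branes $\phi^{Nk}(L)$ are then deformations of $L$ by bounding cochains divisible by $p$. We describe the action of $\phi^N$ on these cochains by requiring one fixed morphism to be closed. This way of producing coordinate changes between Maurer--Cartan spaces is borrowed from Cho--Hong--Lau \cite{CHL}. It gives an analytic self-map of a $p$-adic polydisc that is affine and invertible modulo $p$. The method of Skolem and Bell, in the form given by Poonen \cite{Po}, then applies. As in Fakhruddin's work on periodic points \cite{Fa}, the resulting period is uniform.

Over an infinite field, objects of bounded complexity form a Noetherian space; compare \cite{TV}. The objects whose next $J$ iterates all have large complexity form a closed subset, which shrinks as $J$ grows. These subsets stabilize, so an orbit returns quickly or not at all. Schofield \cite{Sc} used a chain argument of this kind to bound global dimensions. Cantat and Xie \cite{CX} proved an analogous dichotomy for degrees of birational maps by a different method.

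\subsection{Outline of the paper}
Section \ref{sec:background} lists the geometric input and parametrizes objects of bounded complexity. Section \ref{sec:families} constructs the $p$-adic families, and Section \ref{sec:proofs} proves Theorems \ref{thm:main} and \ref{thm:local}. Theorem \ref{thm:field} is proved in Section \ref{sec:field}, and the corollaries in Section \ref{sec:applications}.

\subsection*{Guide to the notation and the conventions}
All categories are $\bZ/2$-graded and cohomologically unital, with the conventions of \cite{Se}. We write $\hom$ for a morphism complex and $\Hom$ for its total cohomology. Isomorphisms have even degree.

The ring $\bZ_p\langle x\rangle$ consists of the power series in one or several variables whose coefficients tend to zero. For a finite extension $K$ of $\bQ_p$, the ring $K\langle t\rangle$ is a principal ideal domain. By Strassman's theorem, a non-zero element of it has finitely many zeros in $\bZ_p$.

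\section{Background on Fukaya categories}\label{sec:background}
\subsection{The geometric input}\label{sec:input}
We use three known facts.
\begin{enumerate}
\item[(F1)] Under Assumption \ref{as:integral}, the branes form an $A_\infty$-category $\cF(M;\bZ_p)$ whose morphism complexes are free of finite rank. Floer cohomology over $\bF_p$ and $\bQ_p$ is obtained by changing coefficients in these complexes. The map $\phi$ induces a quasi-equivalence $\Phi$ with $\Phi(L)=\phi(L)$. See \cite{Se} for case (a) and \cite{Sh} for case (b).
\item[(F2)] If $M$ is Weinstein, the closed exact branes form a full subcategory of the wrapped Fukaya category. The latter is smooth and is split generated by the cocores \cite{CDGG,GPS,Ga}. For generation in the presence of local systems, see \cite{Ab}.
\item[(F3)] After a deformation, a Weinstein manifold admits a Lefschetz fibration with Weinstein fibre \cite{GP}. Its partially wrapped Fukaya category has a full exceptional collection of thimbles \cite{GPS}, and is smooth and proper.
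\end{enumerate}
Fact (F3) gives Assumption \ref{as:field} for closed exact $L$ and $L'$, with the thimbles as the $G_i$. One may have to push $\phi^j(G_i)$ off the stop, which does not change its Floer cohomology with a closed Lagrangian.

\subsection{Objects of bounded complexity}
Consider an $A_\infty$-category over a field $\bK$ that is split generated by $G=\bigoplus_iG_i$. Choose a dg algebra $A$ quasi-isomorphic to $\hom(G,G)$. We identify objects with perfect right $A$-modules and put $|Y|=\dim\Hom(G,Y)$.

Let $W\subset A$ be a graded subspace. A \emph{matrix module of size $n$ over $W$} is a sum $T_\delta$ of $n$ shifted copies of $A$ with differential $d_A+\delta$, where $\delta$ is a strictly triangular matrix with entries in $W$. The following lemma refines an estimate in the proof of \cite[Theorem 2.6]{DHKK}.

\begin{lem}\label{lem:matrix}
Suppose $A$ is smooth. There are an integer $r$ and a finite-dimensional $W\subset A$ with the following property. If $|Y|\leq D$, then $Y\oplus Y[1]$ is quasi-isomorphic to a matrix module of size at most $rD$ over $W$.
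\end{lem}

\begin{proof}
The diagonal bimodule is a direct summand of a finite cell bimodule. Following Thomason \cite{Th}, take the cone of the projection onto the complementary summand. This gives a finite cell bimodule
\[
R=\bigoplus_{i=1}^rA\otimes e_i\otimes A\ \simeq\ A\oplus A[1],
\]
in which $de_i$ is a finite sum of terms $a\,e_j\,a'$ with $j<i$. Let $W$ be spanned by the products of fewer than $r$ of the elements $a'$ that occur.

The module $Y\otimes_AR=\bigoplus_iY\otimes e_i\otimes A$ is quasi-isomorphic to $Y\oplus Y[1]$. Its differential is $d_0+\epsilon$. Here $d_0$ comes from the differentials of $Y$ and $A$, and $\epsilon$ sends $y\otimes e_i\otimes x$ to a sum of terms $\pm\, ya\otimes e_j\otimes a'x$.

Choose a $\bK$-linear contraction $(\iota,\pi,h)$ of $Y$ onto $H^*(Y)$, and extend it $A$-linearly. Since $\epsilon$ lowers the index $i$, the perturbation lemma applies and involves only finite sums. It shows that $Y\otimes_AR$ is homotopy equivalent to $\bigoplus_iH^*(Y)\otimes e_i\otimes A$ with differential
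\[
d_A+\pi\epsilon\iota+\pi\epsilon h\epsilon\iota+\cdots .
\]
Each term contains fewer than $r$ factors $\epsilon$, so this is a matrix module over $W$ of size $r|Y|$.
\end{proof}

\begin{cor}\label{cor:count}
Suppose $A$ is smooth and $\bK$ is finite. There is a constant $C$ such that, for $D\geq1$, at most $e^{CD^2}$ isomorphism classes of objects have $|Y|\leq D$.
\end{cor}

\begin{proof}
There are at most $2^n|\bK|^{n^2\dim W}$ matrix modules of size $n$ over $W$. Suppose one of them, $T$, is quasi-isomorphic to $Y\oplus Y[1]$ with $|Y|\leq D$. Then $T$ is perfect and has cohomology of dimension at most $2D$. So it has a finite-dimensional endomorphism algebra and at most $2D$ indecomposable summands. By the Krull--Schmidt theorem it has at most $2^{2D}$ summands up to isomorphism, and $Y$ is one of them.
\end{proof}

Let $S_D$ be the set of matrix modules of size at most $rD$ over $W$. It is a finite disjoint union of algebraic subsets of finite-dimensional vector spaces. It is therefore Noetherian in the Zariski topology.

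\begin{lem}\label{lem:semicont}
Suppose $A$ is smooth and proper. For each object $X$, the function $\delta\mapsto\dim\Hom(X,T_\delta)$ is upper semicontinuous on $S_D$.
\end{lem}

\begin{proof}
The complex $\hom(X,T_\delta)$ is a sum of $n$ shifted copies of $\hom(X,A)$, with differential perturbed by $\delta$. Contract $\hom(X,A)$ onto its finite-dimensional cohomology and apply the perturbation lemma. The result is a complex on a fixed finite-dimensional space $V$, whose differential $\partial_\delta$ is polynomial in $\delta$. Its cohomology has dimension $\dim V-2\operatorname{rank}\partial_\delta$.
\end{proof}

\section{Families of objects over the $p$-adic disc}\label{sec:families}
In this section $\cA$ is an $A_\infty$-category over $\bZ_p$ whose morphism complexes are free of finite rank. The functor $\Phi:\cA\to\cA$ is cohomologically full and faithful.

\subsection{Reduced models and bounding cochains}
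Call a complex \emph{reduced} if its differential is divisible by $p$. A finite free complex over $\bZ_p$ is the direct sum of a reduced complex and a contractible one: whenever the differential has a unit entry, split off a copy of $\bZ_p\xrightarrow{1}\bZ_p$.

Homological perturbation works over any commutative ring \cite{Ma}. It gives an $A_\infty$-category with the same objects and reduced morphism complexes, together with quasi-isomorphisms to and from $\cA$ that fix the objects. Composing with these, we transfer $\Phi$ without changing its action on objects. So we may and do assume that $\mu^1\equiv0\pmod p$.

Now $\cA\otimes\bF_p$ is its own cohomology category. We will repeatedly use that a map of finite free $\bZ_p$-modules is bijective if it is bijective modulo $p$. For example, $\Phi^1$ is a quasi-isomorphism of reduced complexes, so it is bijective.

For $b\in p\hom^{odd}(Y,Y)$, put
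\[
\fm(b)=\sum_{j\geq1}\mu^j(b,\dots,b),\qquad \Phi_*b=\sum_{j\geq1}\Phi^j(b,\dots,b).
\]
Given such elements $b_0,\dots,b_n$ on objects $Y_0,\dots,Y_n$, define $\mu^n_{b_0,\dots,b_n}$ by inserting them into the operations in all possible ways. All these series converge $p$-adically, and the deformed operations agree with the original ones modulo $p$. For $f\in\hom(Y,Y')$, with $b$ on $Y$ and $b'$ on $Y'$, the $A_\infty$-relations give
\begin{equation}\label{eq:bianchi}
\mu^1_{b,b'}\big(\mu^1_{b,b'}(f)\big)\pm\mu^2_{b,b,b'}(f,\fm(b))\pm\mu^2_{b,b',b'}(\fm(b'),f)=0 .
\end{equation}

If $\fm(b)=0$, we call $b$ a \emph{bounding cochain} and write $Y^b$ for the pair $(Y,b)$. These pairs form an $A_\infty$-category $\widehat\cA$, which contains $\cA$ as the pairs with $b=0$. The functor $\Phi$ extends to $\widehat\cA$, with $\Phi(Y^b)=(\Phi Y)^{\Phi_*b}$.

An \emph{equivalence} is a closed even morphism of $\widehat\cA$ whose reduction is invertible in $\cA\otimes\bF_p$. Composites of equivalences are equivalences, and so are their images under $\Phi$. Composition with an equivalence, on either side, is a chain map up to sign and is bijective modulo $p$. It is therefore an isomorphism of morphism complexes.

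\subsection{The action on bounding cochains}
Let $Y$ be an object such that $\Phi^NY\cong Y$ in $\cA\otimes\bF_p$. Put $\Psi=\Phi^N$, and identify $\hom^{odd}(Y,Y)$ with $\bZ_p^d$. Since the complex is reduced, $d$ is the dimension of its odd cohomology modulo $p$.

\begin{prop}\label{prop:selfmap}
There is $s\in\bZ_p\langle x_1,\dots,x_d\rangle^d$ with the following properties.
\begin{enumerate}
\item Modulo $p$, the series $s$ is an invertible affine map.
\item If $x\in\bZ_p^d$ and $px$ is a bounding cochain, then so is $ps(x)$, and there is an equivalence $Y^{ps(x)}\to\Psi(Y^{px})$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $f\in\hom^{even}(Y,\Psi Y)$ whose reduction is an isomorphism. The element $a=\mu^1(f)/p$ is integral. The linear maps
\[
U(y)=\mu^2(f,y),\qquad U'(x)=\mu^2(\Psi^1x,f)
\]
from $\bZ_p^d$ to $\hom^{odd}(Y,\Psi Y)$ are bijective. In the series $\mu^1_{py,\Psi_*(px)}(f)$, the part of degree $j$ in $(x,y)$ is divisible by $p^j$. Hence
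\begin{equation}\label{eq:closed}
p^{-1}\mu^1_{py,\Psi_*(px)}(f)=a+U(y)+U'(x)+pR(x,y),
\end{equation}
where the components of $R$ lThe expression \eqref{eq:closed} vanishes exactly when
\[
y=-U^{-1}\big(a+U'(x)+pR(x,y)\big).
\]
As a function of $y\in\bZ_p\langle x\rangle^d$, the right-hand side is a contraction. Let $s$ be its fixed point. Then $s(x)\equiv-U^{-1}(a+U'(x))\pmod p$, which proves (1).

Suppose $\fm(px)=0$, and put $b=ps(x)$ and $b'=\Psi_*(px)$. Then $\fm(b')=0$ and $\mu^1_{b,b'}(f)=0$. So \eqref{eq:bianchi} reduces to $\mu^2_{b,b,b'}(f,\fm(b))=0$. The map $\mu^2_{b,b,b'}(f,\cdot)$ is bijective modulo $p$, hence bijective. Thus $\fm(b)=0$, and $f$ is the required equivalence.
\end{proof}

\subsection{Interpolation}
We use the following theorem of Poonen \cite[Theorem 1]{Po}. Suppose $u\in\bZ_p\langle x\rangle^d$ satisfies $u(x)\equiv x\pmod{p^e}$ coefficientwise, with $e>1/(p-1)$. Then there is $v\in\bZ_p\langle x,t\rangle^d$ such that $v(x,k)$ is the $k$th iterate $u^k(x)$ for every $k\in\bN$.

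\begin{prop}\label{prop:interp}
Let $P=pN|\bF_p^d\rtimes GL_d(\bF_p)|$. There is an element $b(t)\in p\hom^{odd}(Y,Y)\otimes\bZ_p\langle t\rangle$ with $b(0)=0$ and $\fm(b(t))=0$, and for each $k\geq1$ an equivalence
\[
f_k:Y^{b(k)}\longrightarrow\Phi^{Pk}Y .
\]
\end{prop}

\begin{proof}
Put $b_n=ps^n(0)$. By induction and Proposition \ref{prop:selfmap}, each $b_n$ is a bounding cochain. The equivalences $Y^{b_{n+1}}\to\Psi(Y^{b_n})$ and their images under powers of $\Psi$ compose to equivalences $Y^{b_n}\to\Psi^nY$.

Let $q=|\bF_p^d\rtimes GL_d(\bF_p)|$. Then $s^q(x)=x+pw(x)$ for some $w\in\bZ_p\langle x\rangle^d$. Therefore $s^{jq}(x)\equiv x+jpw(x)\pmod{p^2}$ for all $j$, and in particular $s^{pq}(x)\equiv x\pmod{p^2}$. Apply Poonen's theorem to $u=s^{pq}$ with $e=2$, which is allowed for every prime. Put $b(t)=pv(0,t)$.

We have $b(k)=b_{pqk}$ and $\Psi^{pqk}=\Phi^{Pk}$, which gives $f_k$. The components of $\fm(b(t))$ lie in $\bZ_p\langle t\rangle$ and vanish on $\bN$. By Strassman's theorem they vanish identically.
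\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:local}}\label{sec:proofs}
\begin{thm}\label{thm:abstract}
Let $\cA$, $\Phi$, $Y$ and $P$ be as in Section \ref{sec:families}. Let $k\in\bN$ range over one residue class modulo $P$.
\begin{enumerate}
\item For every object $X$, the dimension of $\Hom(X,\Phi^kY)\otimes\bQ_p$ is constant with finitely many exceptions, at which it is larger.
\item For every algebraic family of twisted complexes over $\cA\otimes\overline\bQ_p$, the object $\Phi^kY$ belongs to the family for finitely many $k$ or for all but finitely many $k$.
\end{enumerate}
\end{thm}

\begin{proof}
Each $\Phi^jY$ satisfies the same hypothesis as $Y$, with the same $N$ and $d$. So it suffices to consider the objects $\Phi^{Pk}Y$.

(1) Consider the finite free complex
\begin{equation}\label{eq:family}
C_X=\hom(X,Y)\otimes\bZ_p\langle t\rangle,\qquad \partial(t)=\mu^1_{0,b(t)} .
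\end{equation}
Composition with $f_k$ identifies its fibre at $t=k$ with $\hom(X,\Phi^{Pk}Y)$. After tensoring with $\bQ_p$, the cohomology of this fibre has dimension $\operatorname{rank}C_X-2\operatorname{rank}\partial(k)$.

Let $\rho$ be the rank of $\partial(t)$ over the fraction field. We always have $\operatorname{rank}\partial(k)\leq\rho$. Equality holds outside the zero set of a non-zero $\rho\times\rho$ minor, and that set is finite by Strassman's theorem.

(2) The quasi-isomorphism to the reduced model takes algebraic families to algebraic families, because differentials of twisted complexes are strictly triangular. Let the family $T_z$, $z\in Z$, be defined over a finite extension $K$ of $\bQ_p$.

For a closed even morphism $g:Y_1\to Y_2$, consider the condition
\begin{center}
$(*)$\quad composition with $g$ is a quasi-isomorphism $\hom(X,Y_1)\to\hom(X,Y_2)$ for $X=Y_1$ and $X=Y_2$.
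\end{center}
In a cohomologically unital category, $(*)$ says that $g$ is an isomorphism.

Let $E$ be the affine space of even morphisms from the underlying object of $T_z$ to $Y$. Consider the scheme $\operatorname{Spec}K\langle t\rangle\times_KZ\times_KE$. Let $\Sigma$ be the locus of points $(t,z,g)$ at which $g:T_z\to Y^{b(t)}$ is closed and satisfies $(*)$.

All the operations involved are matrices of regular functions on this scheme. Indeed, the insertions of $b(t)$ converge, and the number of insertions of the differential of $T_z$ is bounded. Closedness of $g$ is a closed condition. Condition $(*)$ is the acyclicity of two finite complexes, which is open. So $\Sigma$ is locally closed.

By Chevalley's theorem, the image of $\Sigma$ in $\operatorname{Spec}K\langle t\rangle$ is constructible. As $K\langle t\rangle$ is a principal ideal domain, this image is finite or cofinite.

The point $t=k$ lies in the image if and only if the fibre of $\Sigma$ over it has a $\overline\bQ_p$-point. Composition with $f_k$ identifies the morphism complexes of $Y^{b(k)}$ with those of $\Phi^{Pk}Y$, compatibly with products in cohomology. So such a point exists if and only if $T_z\cong\Phi^{Pk}Y$ for some $z\in Z(\overline\bQ_p)$.
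\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Apply Theorem \ref{thm:abstract} to the category and the functor of (F1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (F2), Corollary \ref{cor:count} applies to the wrapped Fukaya category over $\bF_p$, and $c(k)=|\phi^k(L)|$. If the branes $\phi^k(L)$, $k\in\bN$, are pairwise non-isomorphic over $\bF_p$, that corollary gives (1).

Otherwise $\phi^a(L)\cong\phi^b(L)$ over $\bF_p$ for some $a<b$. By (F2), this isomorphism holds in $\cF(M;\bZ_p)\otimes\bF_p$. Since $\Phi$ is full and faithful, $\phi^{b-a}(L)\cong L$ there. Thus $c$ is periodic, and Theorem \ref{thm:local} gives (2).

The two alternatives exclude each other, since a periodic sequence is bounded.
\end{proof}

\section{Arbitrary coefficients and the proof of Theorem \ref{thm:field}}\label{sec:field}
\begin{lem}\label{lem:return}
Let $u_1,u_2,\dots$ be upper semicontinuous integer-valued functions on a Noetherian space $S$, and let $D\in\bN$. There is $J$ with the following property. If $y\in S$ satisfies $u_j(y)\leq D$ for some $j\geq1$, then it does so for some $1\leq j\leq J$.
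\end{lem}

\begin{proof}
The sets $Z_J=\{y:u_j(y)>D\text{ for }1\leq j\leq J\}$ are closed and decreasing. So for some $J$, the set $Z_J$ equals the intersection of all of them. A point $y$ as in the statement lies outside this intersection, hence outside $Z_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
Put $G=\bigoplus_iG_i$. The object $\phi^{-1}(G)$ is a summand of a twisted complex of $C_0\geq 1$ shifted copies of $G$, for some $C_0$. Hence
\begin{equation}\label{eq:step}
c(k+1)=\dim\Hom(\phi^{-1}(G),\phi^k(L))\leq C_0\,c(k).
\end{equation}

Fix $D$. By Lemma \ref{lem:semicont}, the functions $u_j(\delta)=\dim\Hom(\phi^{-j}(G),T_\delta)$ are upper semicontinuous on $S_D$. Let $J(D)$ be given by Lemma \ref{lem:return} for these functions and the threshold $2D$. It does not depend on $L$.

Suppose $c(k)\leq D$. Lemma \ref{lem:matrix} gives $\delta_k\in S_D$ with $T_{\delta_k}\cong\phi^k(L)\oplus\phi^k(L)[1]$. Then $u_j(\delta_k)=2c(k+j)$ for all $j\geq 1$. Therefore consecutive elements of $\{k:c(k)\leq D\}$ differ by at most $J(D)$. Together with \eqref{eq:step}, this proves \eqref{eq:convex} with $F(D)=C_0^{J(D)}D$.

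If $c(k)$ does not tend to infinity, there is $D\geq c(0)$ such that $c(b)\leq D$ for infinitely many $b$. Taking $a=0$ in \eqref{eq:convex} shows that $c$ is bounded on $\bN$.

Now suppose that $c\leq D$ on $\bN$, so that $\delta_k\in S_D$ is defined for every $k\in\bN$. Give $\bN$ the coarsest topology in which the sets
\[
V_{j,n}=\{k:\dim HF(L',\phi^{k+j}(L))\geq n\},\qquad j,n\in\bN,
\]
are closed. The set $V_{j,n}$ is the preimage under $k\mapsto\delta_k$ of the closed set $\{\delta:\dim\Hom(\phi^{-j}(L'),T_\delta)\geq2n\}$. So this topology is Noetherian. The map $k\mapsto k+1$ is continuous, because it pulls $V_{j,n}$ back to $V_{j+1,n}$.

We now use a theorem of Bell, Ghioca and Tucker \cite{BGT2}. For a continuous self-map of a Noetherian space, the times at which an orbit visits a closed set form a union of finitely many arithmetic progressions and a set of Banach density zero. Thus each $V_{0,n}$ has this form. As in \eqref{eq:step}, the rank of $HF(L',\phi^k(L))$ is at most a constant times $c(k)$. So only finitely many $V_{0,n}$ are non-empty, and the last assertion follows.
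\end{proof}

\begin{rk}\label{rk:flops}
The proof applies to any autoequivalence of a smooth and proper category. Let $f$ be a birational self-map of a projective Calabi--Yau threefold, written as a composition of flops. By \cite{Br}, it lifts to an autoequivalence of the derived category that acts as $f$ on skyscraper sheaves away from the flopped curves.

Suppose the orbit of a point $x$ avoids these curves. Then the orbit of $\mathcal O_x$ has bounded complexity, and $\Hom(\mathcal O_V,\mathcal O_{f^k(x)})\neq0$ exactly when $f^k(x)\in V$. So replacing ``density zero'' by ``finite'' in the categorical statement would prove the dynamical Mordell--Lang conjecture for such orbits. To our knowledge, that case is open. The difficulty is that an orbit which is bounded in characteristic zero may escape modulo $p$.
\end{rk}

\section{Applications}\label{sec:applications}
\begin{proof}[Proof of Corollary \ref{cor:torsion}]
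The set $I=\{k\in\bZ:\phi^k(L)\cong L\text{ over }\overline\bQ_p\}$ is a subgroup of $\bZ$. If $I\neq0$, it contains infinitely many positive multiples of $P$. Apply Theorem \ref{thm:local}(2) to the family consisting of $L$ alone. It shows that $I$ contains all large multiples of $P$, hence $P$ itself. This gives (1).

Suppose $I=0$. Take the complex \eqref{eq:family} with $X=Y=L$, and let $\rho$ be the generic rank of $\partial(t)$. We claim that $\operatorname{rank}\partial(0)<\rho$.

If not, all non-zero elementary divisors of $\partial(t)$ over the local ring of $\bQ_p\langle t\rangle$ at $t=0$ are units. Every cocycle at $t=0$ then lifts to a cocycle over this local ring. After clearing denominators, we obtain a closed even morphism $g(t):Y\to Y^{b(t)}$ over $\bQ_p\langle t\rangle$ such that $g(0)$ is a non-zero multiple of the unit. Condition $(*)$ is open and holds at $t=0$, so it holds at all but finitely many $k\in\bN$. Then $Pk\in I$ for these $k$, which contradicts $I=0$.

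Hence every non-zero $\rho\times\rho$ minor $\Delta_i(t)$ of $\partial(t)$ vanishes at $t=0$, to some order $\kappa_i\geq1$. For large $j$ we have $val_p\,\Delta_i(p^j)=\kappa_ij+\nu_i$, with $\nu_i$ independent of $j$.

The torsion in the cohomology of the fibre at $t=p^j$ is the torsion in $\operatorname{coker}\partial(p^j)$. For large $j$ its order is $p^{\min_i(\kappa_ij+\nu_i)}$, and the minimum is eventually attained by a single index $i$. This gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
Let $B$ be an algebra of finite dimension $\ell$ over a field. Let $E$ be a finite-dimensional right module with minimal syzygies $\Omega^kE$. Its Betti numbers are $\beta_k(E)=\dim\operatorname{Tor}^B_k(E,B/\operatorname{rad}B)$. The $k$th term of the minimal projective resolution has dimension at most $\ell\beta_k(E)$. Therefore
\[
\dim\Omega^kE\leq\ell\beta_k(E),\qquad\beta_{k+1}(E)\leq\ell\beta_k(E),\qquad\beta_{k+j}(E)=\beta_j(\Omega^kE).
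\]

Let $S$ be the disjoint union of the varieties of $B$-module structures on spaces of dimension at most $\ell D$. Each $\beta_j$ is upper semicontinuous on $S$, as one sees by computing it from a fixed finite-rank free resolution of $B/\operatorname{rad}B$. By Lemma \ref{lem:return}, consecutive elements of $\{k:\beta_k(E)\leq D\}$ differ by at most some $J$. If this set is infinite, then $\beta_k(E)\leq\ell^JD$ for all large $k$. If it is finite for every $D$, then $\beta_k(E)\to\infty$.

Now let $E$ be a finitely generated module over a Cohen--Macaulay local ring containing a field. Replacing $E$ by a high syzygy, we may assume it is zero or maximal Cohen--Macaulay. A maximal regular sequence in the ring is then regular on $E$, and dividing by it does not change the Betti numbers. The quotient ring is Artinian and contains a field. By Cohen's theorem it is a finite-dimensional algebra over a coefficient field, so the first case applies.
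\end{proof}

\begin{thebibliography}{CDGG}
\bibitem[Ab]{Ab} M. Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class}, Invent. Math. 189 (2012).
\bibitem[Av]{Av} L. Avramov, \emph{Infinite free resolutions}, in Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998.
\bibitem[Be]{Be} J. Bell, \emph{A generalised Skolem--Mahler--Lech theorem for affine varieties}, J. London Math. Soc. 73 (2006).
\bibitem[BGT1]{BGT1} J. Bell, D. Ghioca, T. Tucker, \emph{The dynamical Mordell--Lang problem for \'etale maps}, Amer. J. Math. 132 (2010).
\bibitem[BGT2]{BGT2} J. Bell, D. Ghioca, T. Tucker, \emph{The dynamical Mordell--Lang problem for Noetherian spaces}, Funct. Approx. Comment. Math. 53 (2015).
\bibitem[BSS]{BSS} J. Bell, M. Satriano, S. Sierra, \emph{On a dynamical Mordell--Lang conjecture for coherent sheaves}, arXiv:1611.05885.
\bibitem[Br]{Br} T. Bridgeland, \emph{Flops and derived categories}, Invent. Math. 147 (2002).
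\bibitem[CX]{CX} S. Cantat, J. Xie, \emph{On degrees of birational mappings}, Math. Res. Lett. 27 (2020).
\bibitem[CDGG]{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, R. Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem[CHL]{CHL} C.-H. Cho, H. Hong, S.-C. Lau, \emph{Gluing localized mirror functors}, arXiv:1810.02045.
\bibitem[DHKK]{DHKK} G. Dimitrov, F. Haiden, L. Katzarkov, M. Kontsevich, \emph{Dynamical systems and categories}, Contemp. Math. 621 (2014).
\bibitem[Fa]{Fa} N. Fakhruddin, \emph{Boundedness results for periodic points on algebraic varieties}, Proc. Indian Acad. Sci. Math. Sci. 111 (2001).
\bibitem[Ga]{Ga} S. Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.
\bibitem[GPS]{GPS} S. Ganatra, J. Pardon, V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).
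\bibitem[GP]{GP} E. Giroux, J. Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).
\bibitem[K1]{K1} Y. B. Kartal, \emph{Iterations of symplectomorphisms and $p$-adic analytic actions on the Fukaya category}, arXiv:2008.08566.
\bibitem[K2]{K2} Y. B. Kartal, \emph{Algebraic sheaves of Floer homology groups via algebraic torus actions on the Fukaya category}, arXiv:2109.12256.
\bibitem[KS]{KS} M. Khovanov, P. Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Ma]{Ma} M. Markl, \emph{Transferring $A_\infty$ (strongly homotopy associative) structures}, Rend. Circ. Mat. Palermo Suppl. 79 (2006).
\bibitem[Po]{Po} B. Poonen, \emph{$p$-adic interpolation of iterates}, Bull. London Math. Soc. 46 (2014).
\bibitem[Ra]{Ra} M. Ramras, \emph{Sequences of Betti numbers}, J. Algebra 66 (1980).
\bibitem[Sc]{Sc} A. Schofield, \emph{Bounding the global dimension in terms of the dimension}, Bull. London Math. Soc. 17 (1985).
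\bibitem[Se]{Se} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.
\bibitem[Sh]{Sh} N. Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016).
\bibitem[Th]{Th} R. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997).
\bibitem[TV]{TV} B. To\"en, M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\end{thebibliography}
\end{document}
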